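\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bk}{\mathbf k}
\newcommand{\bs}{\mathbf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sn}{\mathsf n}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title{The heat equation from a Hamiltonian chain with rare collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider $N$ point masses on a line, each confined to its own cell. Neighboring cells overlap on a length $\epsilon$, and neighboring particles interact through a hard core and a constant repulsive force of very short range. There is no noise and no external forcing, and the uncoupled cells are integrable. We let $N\to\infty$ while the overlap and the range vanish like suitable powers of $1/N$. We prove that up to times $N^3/\epsilon$, with probability tending to one, the energies make the same exchanges as the Markov process that Huveneers obtained with the help of random velocity flips. For two energies, this yields the heat equation and Fourier's law from Newton's equations in a single scaling limit.
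\end{abstract}

\section{Introduction}

In a conducting solid, the energy current $J$ and the temperature $\Theta$ are observed to satisfy Fourier's law
\[
J=-\varkappa\,\nabla\Theta .
\]
To deduce this relation from Newton's equations is a classical problem \cite{BLR}. For chains of confined particles that collide with their neighbors, numerical evidence has existed for a long time \cite{CFVV,PR}.

Gaspard and Gilbert \cite{GG} suggested approaching the problem through rare collisions, in two steps. One first derives a Markov process for the energies of a fixed number of particles, and one then takes its hydrodynamic limit. For weak smooth couplings, the first step is due to Liverani and Olla \cite{LO} in the presence of noise, and to Dolgopyat and Liverani \cite{DL} for Anosov flows. For rare collisions between chaotic billiards, see the heuristic and numerical study \cite{BGNST} and the law of the first encounter in \cite{DN}.

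Huveneers \cite{H} found a geometry in which the second step can be elementary. His particles move in intervals that overlap slightly, and their velocities are reversed at Poisson times. As the overlap vanishes, with $N$ fixed, the energies converge to an exchange process, which is the simple symmetric exclusion process (SSEP) when there are two energies. Two things separate this from a mechanical derivation of the heat equation: the dynamics is random, and the limits are taken one after the other. The hope of going beyond the two steps is expressed in \cite{H}.

We remove both restrictions. We keep the geometry of \cite{H}, suppress the noise, and add to the hard core a repulsive force of very short range. The result is an autonomous, time-reversible Hamiltonian chain with identical cells, nearest-neighbor interactions and one degree of freedom per site. Only the initial condition is random. We show that this chain follows the exchange process of \cite{H} beyond the diffusive time scale, with $N$ as large as a power of $1/\epsilon$.

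The closest deterministic results are of two kinds. Canestrari, Liverani and Olla \cite{CLO} derived the heat equation for the mean energy of a harmonic chain, also with a small parameter polynomial in $1/N$. Their chain is driven by an external field generated by expanding maps, so it is not Hamiltonian. On the other hand, it needs no rarefaction. For hard spheres in dimensions two and three, Fourier's law has been reached through the Boltzmann equation \cite{BGS,DHM}. In \cite{DHM} the collision rate may grow like a power of $\log|\log\epsilon|$, where $\epsilon$ is the diameter. We know of no earlier derivation of the heat equation for a Hamiltonian chain.

The proof has two parts. First we show that adding a very small noise hardly changes the law of the sequence of collisions. This is a shadowing argument in an anti-integrable regime \cite{AA}. That shadowing alone does not control statistics is stressed in \cite{T}; here we also compute the Jacobian of the shadowing map, by an identity akin to Hill's formula \cite{MM}. Small noise is known to make strongly but non-uniformly hyperbolic maps tractable \cite{BXY}. Second, we analyze the noisy chain through its resolvent, an idea taken from the theory of metastability \cite{LMS}. We never prove that this chain is ergodic. We show that all bonds have the same activity, and we identify this activity by a law of large numbers along the chain.

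Section \ref{s:model} states the results, and Section \ref{s:dyn} describes the dynamics. In Section \ref{s:proof} the theorem is reduced to two lemmas, which are proved in Sections \ref{s:trace} and \ref{s:shadow}. Section \ref{s:free} contains the estimates on the uncoupled motion.

\section{Model and result}\label{s:model}

\subsection{The model}

Place $N$ cells of length one in a row, so that consecutive cells overlap on a length $\epsilon$. Cell $k$ contains a particle of unit mass, with position $q_k\in[0,1]$ relative to the cell and velocity $p_k$. The particle is reflected by the two walls of its own cell and does not see the other walls. Put
\[
d_k=1-q_k+q_{k+1},
\]
so that the distance between particles $k$ and $k+1$ is $d_k-\epsilon$. We call $(k,k+1)$ the bond $k$. For $\mathsf F>0$ and $\epsilon<\delta<1/4$, the Hamiltonian is
\begin{equation}\label{e:H}
\sum_{k=1}^N\frac{p_k^2}2+\sum_{k=1}^{N-1}V(d_k),\qquad
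V(d)=\begin{cases}+\infty,&d<\epsilon,\\ \mathsf F\,(\delta-d),&\epsilon\le d\le\delta,\\ 0,&d\ge\delta .\end{cases}
\end{equation}
This is the hard core with a linear ramp of Hemmer and Stell \cite{HS}. A \emph{collision} is a contact of the hard cores, at which the two velocities are exchanged. We write
\[
\rho=\epsilon/\delta .
\]

Fix $\mathsf v_-\in(0,1/4]$, and choose any speeds $\mathsf v_1,\dots,\mathsf v_N\in[\mathsf v_-,1/4]$. The upper bound is only a choice of the unit of time. Let $\mathsf e_k=\mathsf v_k^2/2$. The initial condition is uniformly distributed on the set of states such that $d_k\ge\epsilon$ and $\big||p_k|-\mathsf v_k\big|\le\rho$ for all $k$.

\subsection{The result}

Let $\cE^\epsilon_k(t)=\frac12p_k(t/\epsilon)^2$. Let $\cE(t)$ be the Markov process of \cite{H}. It starts from $(\mathsf e_1,\dots,\mathsf e_N)$, and the energies $e,e'$ at two neighboring sites are exchanged at rate
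\[
\gamma(e,e')=\tfrac12\max\{\sqrt{2e},\sqrt{2e'}\}.
\]

\begin{theorem}\label{t:main}
There are an absolute constant $K$ and a constant $C=C(\mathsf F,\mathsf v_-)$ with the following property. Assume that
\begin{equation}\label{e:scaling}
\rho\le N^{-30},\qquad \delta\le\rho^K ,
\end{equation}
and let $1\le T\le N^3$. Then $\cE^\epsilon$ and $\cE$ can be coupled so that, with probability at least $1-CN^{-1/12}$, there is an increasing homeomorphism $\phi$ of $\R_+$ with
\[
\sup_{t}|\phi(t)-t|\le CN^{-1/12}\,T,\qquad
\sup_{t\le T}\,\max_k\big|\cE^\epsilon_k(t)-\cE_k(\phi(t))\big|\le C\rho .
\]
\end{theorem}

One may take for instance $\delta=N^{-30K}$ and $\epsilon=N^{-30K-30}$.

\begin{corollary}[Heat equation and Fourier's law]\label{c:heat}
Let $N\to\infty$ under \eqref{e:scaling}. Suppose that the $\mathsf e_k$ take two fixed values $\mathsf e,\mathsf e'$, and that the measures $\frac1N\sum_k\mathsf e_k\delta_{k/N}$ converge weakly to $e_0(x)\,dx$. Let $\gamma=\gamma(\mathsf e,\mathsf e')$, and let $e(x,t)$ be the solution on $[0,1]$ of
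\[
\partial_te=\gamma\,\partial_x^2e,\qquad \partial_xe(0,t)=\partial_xe(1,t)=0,\qquad e(\cdot,0)=e_0 .
\]
Then, for every continuous $G$ and every $x\in(0,1)$,
\begin{align}
\frac1N\sum_kG(k/N)\,\cE^\epsilon_k(N^2t)&\longrightarrow\int_0^1G(y)\,e(y,t)\,dy,\label{e:heat}\\
\frac1N\sum_{k\le xN}\big(\cE^\epsilon_k(0)-\cE^\epsilon_k(N^2t)\big)&\longrightarrow-\gamma\int_0^t\partial_xe(x,s)\,ds,\label{e:fourier}
\end{align}
in probability, uniformly for $t$ in bounded intervals.
\end{corollary}

The left side of \eqref{e:fourier} is the rescaled energy that has crossed the point $x$, up to a vanishing potential energy. So \eqref{e:fourier} is Fourier's law for the kinetic temperature $\Theta=2e$, with $\varkappa=\gamma/2$.

\subsection{Remarks}

\begin{remark}
Two neighbors come within range of the force after a time of order $1/\delta$. A fraction of order $\rho$ of these encounters contain a collision. The others change the energies by $O(\delta)$ only, and transport nothing on our time scale. However, this change depends on the impact parameter, and the next flight amplifies it. A perturbation grows in this way by a factor of order $1/\delta$ per encounter. This instability replaces the noise of \cite{H}. The strength $\mathsf F$ disappears in the limit, but the proof needs $\mathsf F\ne0$.
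\end{remark}

\begin{remark}
There is no Diophantine condition, since the small spread of the initial speeds makes resonances unlikely. The size of the system is used in the proof, and we claim nothing for fixed $N$.
\end{remark}

\begin{remark}
The theorem concerns rare collisions in an isolated chain. It says nothing about fixed $\epsilon$ or about heat baths. As in \cite{H}, collisions permute the speeds, so the local equilibrium is not Maxwellian. We have not tried to optimize the exponents.
\end{remark}

\subsection{Notations}

\noindent\textbf{Constants.} The constants $C,c>0$ depend only on $\mathsf F$ and $\mathsf v_-$. We may assume that $N$ is large.

\noindent\textbf{Small parameters.} We set
\[
\kappa=\delta^{5/K}\le\rho^5,\qquad \sigma=\delta^{3/2}.
\]
The first is a safety margin, and the second is the size of the auxiliary noise. We write $\tO(x)$ for a quantity bounded by $C\kappa^{-A}x$, where $A$ is an absolute constant that does not depend on $K$. We choose $K\ge20$ so large that each of the finitely many terms $\tO(\delta^{1/4})$ below is $O(\kappa^2)$.

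\noindent\textbf{Words and boxes.} A word $\bk=(k_1,\dots,k_n)$ is a finite list of bonds, and $\bk j$ is the word $\bk$ followed by $j$. Let $\mathsf v_k(\bk)$ be the speeds obtained from $\mathsf v_1,\dots,\mathsf v_N$ by making the exchanges listed in $\bk$. Let $\gamma_j(\bk)=\frac12\max\{\mathsf v_j(\bk),\mathsf v_{j+1}(\bk)\}$. The box $B_\bk$ is the set of states with $q_k\in[0,1]$ and $\big||p_k|-\mathsf v_k(\bk)\big|\le\rho$ for all $k$. Its normalized Lebesgue measure is $\mu_\bk$, or simply $\mu$. All boxes have the same volume. The initial law differs from $\mu_\emptyset$ by $O(N\epsilon^2)$ in total variation, so we start from $\mu_\emptyset$.

\noindent\textbf{Norms.} For a measure, $\|\cdot\|$ is the total variation norm. For a real number, it is the distance to the integers.

\section{The dynamics}\label{s:dyn}

\subsection{Meetings}

The \emph{free motion} is the motion with $V=0$. It preserves every $\mu_\bk$. A free particle of energy $e$ hits the walls at times spaced by $\tau(e)=(2e)^{-1/2}$. One such wall time $a$ and the energy $e$ are local coordinates, in which Lebesgue measure is $da\,de$.

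Given a state, let it move freely for all positive and negative times. A \emph{pair} on bond $k$ consists of a time $a$ at which particle $k$ hits its right wall and a time $b$ at which particle $k+1$ hits its left wall. Let $u,v$ be the speeds of these two particles and $e,e'$ their energies. The \emph{date} of the pair is $(a+b)/2$, and we put
\[
w=\frac{a-b}\delta,\qquad \hat w=\frac1{\min(u,v)} .
\]
We call $w$ the parameter of the pair. If $a$ and $b$ are close, the minimum of $d_k$ near that date is $\delta|w|/\hat w$. The pair is a \emph{meeting} if $|w|<\hat w$. A meeting is \emph{hard} if $|w|<\rho\hat w$, and \emph{soft} otherwise.

A pair is \emph{$r$-singular} if $|w|\le\hat w+r$ and one of the following holds:
\begin{itemize}
\item its date is within $r$ of an integer;
\item $|u-v|\le r$;
\item $|w|$ is within $r$ of one of the numbers $\rho/u,\ \rho/v,\ 1/u,\ 1/v$.
\end{itemize}
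A state is \emph{$r$-regular} if it has no $r$-singular pair dated in $[-r,1+r]$.

\subsection{One encounter}

\begin{lemma}\label{l:enc}
Consider a meeting that is not $\kappa/4$-singular, and the true motion of the two particles that agrees with the free one until $d_k=\delta$. It leaves the zone $d_k<\delta$ after a time $O(\delta)$, with one collision if the meeting is hard and none if it is soft. It then agrees with a free motion that has a meeting of the same type. The wall times and energies of this outgoing meeting are
\[
(a+\delta\psi_1,\ e+\delta g),\qquad (b+\delta\psi_2,\ e'-\delta g).
\]
They belong to particles $k$ and $k+1$ in this order if the meeting is soft, and in the opposite order if it is hard. Moreover:
\begin{enumerate}
\item $g,\psi_1,\psi_2$ are locally smooth functions of $(w,e,e')$. They are $O(1)$, and their derivatives of order one and two are $\tO(1)$.
\item $\partial_w\psi_i=\tO(\delta)$. For a soft meeting, $\psi_i=\tO(\delta)$ as well.
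\item Either $g$ vanishes identically near the given data, or $|\partial_wg|\ge c$. We call the encounter \emph{passive} or \emph{active} accordingly. Soft encounters are active.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, assume $u<v$. Put $\xi=(1-q_k)/\delta$ and $\eta=q_{k+1}/\delta$, and measure time in units of $\delta$. The point $(\xi,\eta)$ is reflected by the axes and by the line $\xi+\eta=\rho$. It has acceleration $(h,h)$ where $\xi+\eta<1$, with $h=\mathsf F\delta$. We treat $h$ as a parameter.

Take first $h=0$ and unfold the reflections at the axes. The path becomes a line, which enters the square $|\xi|+|\eta|<1$ and is reflected at most once by the square $|\xi|+|\eta|=\rho$. The incoming line crosses the axes at distances $u|w|$ and $v|w|$ from the origin.

The collision is head-on if $-\rho/v<w<\rho/u$. It is an overtaking if $-\rho/u<w<-\rho/v$. In both cases $\psi_2=-\rho/v$, while $\psi_1=-\rho/u$ in the first case and $\psi_1=\rho/u$ in the second. Hence the outgoing parameter is the mirror image of $w$ in the interval concerned. For a soft meeting, $\psi_1=\psi_2=0$.

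The path therefore stays at distance at least $c\kappa$ from the vertices of both squares. It has a bounded number of events (entry, reflections, collision, exit), each with normal velocity at least $c\kappa$. For small $h$, each event time is a root of a quadratic equation whose derivative at that root is at least $c\kappa$ in modulus. So the same events occur for $0\le h\le\mathsf F\delta$. Their times and places are smooth in $(w,e,e',h)$, with derivatives $\tO(1)$ up to order three.

In the zone, $\dot\xi^2/2-h\xi$ and $\dot\eta^2/2-h\eta$ are conserved, except at the collision, where the kinetic energies are exchanged. With obvious subscripts, this gives
\[
g/\mathsf F=\xi_{\rm out}-\xi_{\rm in}\quad\text{(soft)},\qquad
g/\mathsf F=\xi_{\rm coll}-\xi_{\rm in}+\eta_{\rm out}-\eta_{\rm coll}\quad\text{(hard)}.
\]
Claims 1 and 2 follow.

For claim 3 it is enough to compute at $h=0$. Let $\alpha=uv/(u+v)$ and $\beta=uv/(v-u)$. Then $\partial_w\xi_{\rm in}$ equals $\alpha$ for $w>-1/v$ and $-\beta$ otherwise. For a soft meeting, $\partial_w\xi_{\rm out}$ equals $-\alpha$ for $w<1/v$ and $\beta$ otherwise. So $\partial_wg/\mathsf F$ is $-2\alpha$ or $\beta-\alpha=2u^2v/(v^2-u^2)$. For an overtaking, $\partial_w\xi_{\rm in}=\partial_w\xi_{\rm out}=\alpha$ and $\partial_w\xi_{\rm coll}=-\beta$, so that $\partial_wg/\mathsf F=-2(\alpha+\beta)$. All these values are bounded away from zero.

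Finally, in a head-on collision no wall is touched inside the zone, also for $h>0$. Momentum and energy are then conserved, the velocities are exactly exchanged, and $g=0$.
\end{proof}

\subsection{An auxiliary noise}

We cut time into steps of length one. During a step, a particle travels less than $1/3$, so it has at most one meeting. On a $\kappa$-regular state, the Hamiltonian time-one map thus applies Lemma \ref{l:enc} to each meeting dated in $(0,1)$, and moves the other particles freely.

Let $\bs=(s_1,\dots,s_{N-1})\in[-\sigma,\sigma]^{N-1}$. We define a map $T_\bs$ on $\kappa$-regular states. For each soft meeting dated in $(0,1)$, on bond $k$ say, first replace $(e,e')$ by $(e+s_k,e'-s_k)$, keeping $a$ and $b$ fixed. We call this a \emph{kick}. Then apply the Hamiltonian time-one map. Since $\sigma\ll\kappa$, the kicks change neither the list of these meetings nor their types. Hence
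\begin{equation}\label{e:inj}
T_\bs\text{ is injective and preserves Lebesgue measure.}
\end{equation}
From now on, the $s_k$ are independent and uniform on $[-\sigma,\sigma]$, and they are drawn afresh at each step.

The \emph{bad set} $\cB$ of a box consists of the states with one of the following properties:
\begin{itemize}
\item the state is not $2\kappa$-regular;
\item it has a meeting dated in $(-1,1]$ and another one dated in $(-1,1+\kappa/\delta]$;
\item it has a meeting dated in $(0,1]$ in which one speed is within $\kappa$ of an endpoint of its interval.
\end{itemize}
We check in Section \ref{s:free} that
\begin{equation}\label{e:bad}
\mu(\cB)\le C\delta\rho^3 .
\end{equation}

We use two killed Markov chains. Functions are set to zero after killing.

The \emph{noisy chain}, with kernel $\mathcal P$, lives on the couples $(x,\bk)$ with $x\in B_\bk$. It is killed if $x\in\cB$. Otherwise it moves to $(T_\bs x,\bk j)$ if $x$ has a hard meeting on bond $j$ dated in $(0,1]$, and to $(T_\bs x,\bk)$ if there is no such meeting.

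The \emph{soft chain}, with kernel $Q$, lives on one box $B$. It moves from $x$ to $T_\bs x$. It is killed if $x$ is not $\kappa$-regular, if $x$ has a hard meeting dated in $(0,1]$, or if $T_\bs x\notin B$. Each of these rules involves one bond at a time. By \eqref{e:inj}, $\mu Q\le\mu$. The adjoint $Q^*$ of $Q$ in $L^2(\mu)$ is the kernel of the \emph{dual chain}, which applies the maps $T_\bs^{-1}$.

Let $H_j$ be the set of states that have a hard meeting on bond $j$ dated in $(-1,0]$. By Lemma \ref{l:free} below,
\begin{equation}\label{e:rate}
\mu_\bk(H_j)=\mu_{\bk j}(H_j)=\epsilon\gamma_j(\bk)\,(1+O(\rho)).
\end{equation}
The same holds for dates in $(0,1]$. Together with \eqref{e:bad}, this gives $\mu(1-Q1)\le CN\epsilon$.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

The first lemma says that a function which is almost invariant under the soft chain has the same mean after a collision on any bond.

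\begin{lemma}\label{l:trace}
Let $B$ be a box, and let $f:B\to[0,1]$ satisfy
\begin{equation}\label{e:harm}
|f-Qf|\le N\epsilon+\one_\cB+(1-Q1).
\end{equation}
Then there is $\bar f\in[0,1]$ such that
\[
\max_j\big|\mu(f\,|\,H_j)-\bar f\big|\le CN^{-5},\qquad \big|\mu(f)-\bar f\big|\le CN^{-1/3}.
\]
\end{lemma}

The second lemma removes the noise. For a Hamiltonian orbit, let $\bk_t$ be the word of the collisions up to time $t$. For both dynamics, the \emph{itinerary} is the sequence of the words at times $0,1,\dots,n$.

\begin{lemma}\label{l:shadow}
Let $n\le3N^3/\epsilon$, and start both dynamics from $\mu_\emptyset$. Let $\mathcal G$ be the event that the Hamiltonian orbit satisfies $\big||p_k(t)|-\mathsf v_k(\bk_t)\big|\le2\rho$ for all $k$ and all $t\le n$. Then, for every set $\mathcal A$ of itineraries,
\begin{multline*}
\mathsf P(\text{the Hamiltonian itinerary is in }\mathcal A,\text{ and }\mathcal G\text{ holds})\\
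\ge\mathsf P(\text{the noisy chain is alive at time $n$, with itinerary in }\mathcal A)-C\rho .
\end{multline*}
\end{lemma}

\subsection{One step}

Start the noisy chain from $\mu_\bk$ with the word $\bk$. By \eqref{e:inj} and Lemma \ref{l:enc}, its law after one step is dominated by the measure that equals $\one_{H_j}\mu_{\bk j}$ on the word $\bk j$, and $\mu_\bk$ restricted to the complement of $\bigcup_jH_j$ on the word $\bk$. The dominating measure has mass $1+O(N^2\epsilon^2)$, and the dominated one has mass $1-O(\delta\rho^3)$. So they differ by $O(\delta\rho^3)=O(\epsilon\rho^2)$. For $0\le f\le1$, writing $f_\bk=f(\cdot,\bk)$, we get
\begin{equation}\label{e:step}
\mu_\bk\big((\mathcal Pf)_\bk\big)=\mu_\bk(f_\bk)+\sum_j\Big(\mu_{\bk j}(f_{\bk j}\one_{H_j})-\mu_\bk(f_\bk\one_{H_j})\Big)+O(\epsilon\rho^2).
\end{equation}

\subsection{The resolvent}

Let $\Lambda=N^{1/4}/T$, and define $\lambda$ by $\lambda/(1-\lambda)=\epsilon\Lambda$. Given $0\le h(x,\bk)\le1$, put
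\[
f=\sum_{n\ge0}\lambda(1-\lambda)^n\mathcal P^nh,\qquad\text{so that}\qquad f=\lambda h+(1-\lambda)\mathcal Pf .
\]
Since $\lambda\le N\epsilon$, every $f_\bk$ satisfies \eqref{e:harm}. Let $\bar f(\bk)$ be the number given by Lemma \ref{l:trace}, and let $\bar h(\bk)=\mu_\bk(h_\bk)$. The word of the exchanges of $\cE$ is a Markov process with generator
\[
\mathcal L\varphi(\bk)=\sum_j\gamma_j(\bk)\big(\varphi(\bk j)-\varphi(\bk)\big).
\]
By \eqref{e:rate} and the first estimate of Lemma \ref{l:trace}, the sum in \eqref{e:step} equals $\epsilon\mathcal L\bar f(\bk)+O(\epsilon N^{-4})$. Integrating the equation for $f$ against $\mu_\bk$ thus gives
\[
\Lambda\big(\mu_\bk(f_\bk)-\bar h(\bk)\big)=\mathcal L\bar f(\bk)+O(N^{-4}).
\]
The second estimate of the lemma and the bound $\Lambda\ge N^{-3}$ turn this into
\[
(\Lambda-\mathcal L)\bar f=\Lambda\big(\bar h+O(N^{-1/3})\big).
\]
The operator $R=\Lambda(\Lambda-\mathcal L)^{-1}$ is a Markov kernel. Therefore, uniformly in $h$ and $\bk$,
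\begin{equation}\label{e:res}
\mu_\bk(f_\bk)=\sum_{\bk'}R(\bk,\bk')\,\mu_{\bk'}(h_{\bk'})+O(N^{-1/3}).
\end{equation}
In other words, start the noisy chain from $\mu_\bk$ and observe it at an independent geometric time. Up to $O(N^{-1/3})$ in total variation, it is alive, its word $\bk'$ has law $R(\bk,\cdot)$, and given $\bk'$ its state has law $\mu_{\bk'}$.

\subsection{The coupling}

Let $n_1\le n_2\le\dots$ be the partial sums of independent copies of this geometric time. Let $t_1<t_2<\dots$ be the points of an independent Poisson process of rate $\Lambda$. Put $L=\lceil2N^{1/4}\rceil$. By Kolmogorov's inequality, with probability $1-O(N^{-1/12})$,
\begin{equation}\label{e:times}
|\epsilon n_i-i/\Lambda|+|t_i-i/\Lambda|\le N^{-1/12}\,T\qquad\text{for all }i\le2L .
\end{equation}
On this event, $T/\epsilon<n_L<n<n_{2L}$, where $n=\lfloor3T/\epsilon\rfloor$.

Apply \eqref{e:res} $2L$ times. With probability $1-O(N^{-1/12})$, the noisy chain is alive at time $n_{2L}$, and hence at time $n$. Moreover, the joint law of its words at $n_1,\dots,n_L$ is within $O(N^{-1/12})$ of that of the words of $\cE$ at $t_1,\dots,t_L$. By Lemma \ref{l:shadow}, the same is true of the Hamiltonian words $\bk_{n_1},\dots,\bk_{n_L}$, and $\mathcal G$ has probability $1-O(N^{-1/12})$.

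We can thus couple the two processes so that, with probability $1-O(N^{-1/12})$, the two lists of words agree and both \eqref{e:times} and $\mathcal G$ hold. The two processes then make the same exchanges in the same order. An exchange that occurs in $(\epsilon n_{i-1},\epsilon n_i]$ for $\cE^\epsilon$ occurs in $(t_{i-1},t_i]$ for $\cE$, with $n_0=t_0=0$. Let $\phi$ send $0$ to $0$, $\epsilon n_L$ to $t_L$, and each rescaled collision time in between to the corresponding jump time. Extend it linearly between these points, and with slope one afterwards. Both bounds of the theorem follow. \qed

\subsection{Proof of Corollary \ref{c:heat}}

Exchanging equal energies has no effect, so $\cE$ is the SSEP with rate $\gamma$. For $l\ge0$, let
\[
Z_l(t)=\frac1N\sum_k\cos\big(\pi l(k-\tfrac12)/N\big)\,\cE_k(N^2t).
\]
Then $dZ_l=-4\gamma N^2\sin^2(\pi l/2N)\,Z_l\,dt+dM_l$, where the martingale $M_l$ has variance at most $Cl^2t/N$. Doob's inequality gives \eqref{e:heat} for $\cE$ when $G$ is a cosine. As the energies are bounded, this extends to continuous $G$ and to $G=\one_{[0,x]}$.

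The limit is continuous in $t$. So Theorem \ref{t:main}, with $T$ a multiple of $N^2$, transfers the convergence to $\cE^\epsilon$. Finally, $\int_0^x(e_0(y)-e(y,t))\,dy$ equals the right side of \eqref{e:fourier}. \qed

\section{Proof of Lemma \ref{l:trace}}\label{s:trace}

\subsection{Method}

For an interval $W$, let $A_k^-(W)$ be the set of states with a meeting on bond $k$ that has $w\in W$ and is dated in $(0,1]$. Define $A_k^+(W)$ in the same way with dates in $(-1,0]$. Both sets have measure $c_k\delta|W|$ for the intervals used below, where $c_k$ is of order one and does not depend on $W$. Put
\[
f_k^\pm(W)=\mu\big(f\,|\,A_k^\pm(W)\big).
\]
With $\rho'=N^{-6}$, we use three intervals:
\[
J=[\tfrac12,1],\qquad I=[\rho',2\rho'],\qquad H=[-\rho_k,\rho_k].
\]
Here $\rho_k$ is $\rho$ divided by the smaller of the two central speeds of the box on bond $k$. Meetings with $w$ in $I$ or $J$ are soft, and $\mu(f\,|\,H_k)=f_k^+(H)+O(\rho)$.

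Soft meetings are much more frequent than collisions, so $f$ is almost insensitive to their kicks. We use this to compare the means over $I$ and $J$ on neighboring bonds, and then to compare them with $\mu(f)$. The interval $H$ is too short for such an argument. Instead, we show that after one more encounter the chain has forgotten whether it started from $H$ or from $I$.

\subsection{Elementary estimates}

By \eqref{e:harm}, $\mu(|f-Qf|)\le CN\epsilon$. Since $\mu Q\le\mu$, we also have $\|\mu-\mu Q\|\le CN\epsilon$ and
\[
\iint\mu(dx)\,Q(x,dy)\,\big(f(y)-f(x)\big)^2\le2\mu\big(f(f-Qf)\big)\le CN\epsilon .
\]
For every $E\subset B$, the Cauchy--Schwarz inequality then gives
\begin{equation}\label{e:move}
\big|\mu(f\one_E)-\mu(f\,Q\one_E)\big|+\big|\mu(f\one_E)-\mu(f\,Q^*\one_E)\big|\le C\sqrt{N\epsilon\,\mu(E)}+CN\epsilon .
\end{equation}

Let $W\in\{I,J\}$. A soft encounter changes $w$ and the date by much less than $\kappa$. So $Q\one_{A_k^+(W)}=\one_{A_k^-(W)}$, except on $\cB$ and on the states whose meeting has $w$ within $\kappa$ of an endpoint of $W$. These \emph{exceptional} states have measure $O(\delta\rho^3)$. By \eqref{e:move},
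\begin{equation}\label{e:pm}
|f_k^+(W)-f_k^-(W)|\le CN^{-6}.
\end{equation}

\subsection{Proof of the lemma}

\paragraph{1. Neighboring bonds.}
Let $W\in\{I,J\}$. We show that
\begin{equation}\label{e:nb}
|f_k^-(W)-f_{k+1}^+(J)|\le CN^{-6}.
\end{equation}
Let $\theta=N^{-7}$ and $M=\lfloor\theta/\delta\rfloor$. A \emph{double meeting} consists of a meeting on bond $k$ with $w\in W$, followed by a meeting on bond $k+1$ with $w\in J$, at one of the next $M$ visits of particle $k+1$ to its right wall. Let $G(x)$ count the double meetings of $x$ whose first member is dated in $(-1,0]$. Let $G'(x)$ count those whose second member is dated in $(0,1]$. The free motion preserves $\mu$, so $G$ and $G'$ have the same mean $\mathsf m$. It is of order $\delta\theta|W|$, hence $\mathsf m\ge c\delta N^{-13}$.

Call a double meeting \emph{isolated} if no other meeting is dated within distance $2$ of the interval between its two dates. Let $E$ and $E'$ be the sets of states for which $G$ and $G'$, respectively, count an isolated one. Given a double meeting, a third meeting on another bond has probability $O(N\theta)$ by Lemma \ref{l:free}(1). A third meeting on bond $k$ or $k+1$ forces the speeds into a set of probability $O(\theta)$, by Lemma \ref{l:free}(2). Thus $\one_E\le G$, $\one_{E'}\le G'$, and
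\begin{equation}\label{e:iso}
\mu(G-\one_E)+\mu(G'-\one_{E'})\le CN\theta\,\mathsf m .
\end{equation}

Running the free motion until the second date lies in $(0,1]$ maps $E$ onto $E'$ and preserves $\mu$. By isolation, the pieces of orbit used are disjoint. At each of their steps, $Q$ either is the free motion or kills. So $f$ changes in such a step by at most $|f-Qf|+1-Q1$. Summing over the steps,
\begin{equation}\label{e:EE}
|\mu(f\one_E)-\mu(f\one_{E'})|\le CN\epsilon .
\end{equation}

Now let $x$ be a state that is not exceptional. If $x\notin A_k^-(W)$, then $QG(x)=0$. If $x\in A_k^-(W)$, then particle $k+1$ leaves the encounter with energy
\[
e'-s-\delta g(w,e+s,e'-s),
\]
whose derivative in $s$ is $-1+\tO(\delta)$. Particle $k+2$ moves freely during the step. We apply Lemma \ref{l:fourier}, integrating over the state of particle $k+2$. It shows that $QG$ equals $M\delta|J|\,|p_{k+2}|/2$ on $A_k^-(W)$, up to an error of $L^1$ norm $C\delta^{11/10}$. This value is $(1+O(\rho))\,\mathsf m/\mu(A_k^-(W))$. On exceptional states we use $Q\one_E\le1$. With \eqref{e:iso}, we obtain
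\[
\Big\|Q\one_E-\frac{\mathsf m}{\mu(A_k^-(W))}\one_{A_k^-(W)}\Big\|_{L^1(\mu)}
\le C\big(N\theta\,\mathsf m+\delta^{11/10}+\delta\rho^3\big)\le CN^{-6}\,\mathsf m .
\]
Since $N\epsilon/\mathsf m\le CN^{-16}$, \eqref{e:move} yields $\mu(f\one_E)/\mathsf m=f_k^-(W)+O(N^{-6})$.

The same argument applies to $E'$ and the dual chain. The Hamiltonian flow is reversible, so Lemma \ref{l:enc} describes the backward encounter on bond $k+1$, outside the time reversal of an exceptional set. Removing the kick then gives particle $k+1$ an energy of the form $e_*-s$, and we integrate over the state of particle $k$. We get $\mu(f\one_{E'})/\mathsf m=f_{k+1}^+(J)+O(N^{-6})$. With \eqref{e:EE}, this proves \eqref{e:nb}.

The argument also works with $k-1$ in place of $k+1$. Put $\bar f=f_1^+(J)$. Chaining at most $N$ of the estimates \eqref{e:pm} and \eqref{e:nb}, we find
\begin{equation}\label{e:all}
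|f_k^\pm(W)-\bar f|\le CN^{-5}\qquad\text{for all $k$ and }W\in\{I,J\}.
\end{equation}

\paragraph{2. The law of large numbers.}
Let now $\theta=N^{-1/3}$ and $M=\lfloor\theta/\delta\rfloor$. Let $C_k$ be the event that bond $k$ has exactly one meeting dated in $(0,M]$, and that this meeting has $w\in J$. By Lemma \ref{l:free},
\[
\mu(C_k)=(1+O(\theta))\,M\mu(A_k^-(J)),
\]
which is of order $\theta$. Start the soft chain $X$ from $\mu(\cdot\,|\,C_k)$, and let $\sn$ be the step that contains the date of this meeting. Since $\mu Q^n\le\mu$, the probability of being killed before $\sn$ and the difference $|\mu(f\,|\,C_k)-\mathsf Ef(X_{\sn-1})|$ are both at most $CMN\epsilon/\mu(C_k)\le CN\rho$.

By Lemma \ref{l:free}(1), the initial law of particles $1,\dots,k$ has a bounded density with respect to their law under $\mu$. Until the first meeting on bond $k$, these particles evolve as a soft chain of their own. Hence the probability that bond $k-1$ has a meeting before bond $k$ is at most $CM\delta\le C\theta$. The same holds for bond $k+1$.

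So $X_{\sn-1}\in A_k^-(J)$ with probability $1-O(\theta)$. On this event, the law of $X_{\sn-1}$ is dominated by
\[
M\,\one_{A_k^-(J)}\,\mu/\mu(C_k)=(1+O(\theta))\,\mu(\cdot\,|\,A_k^-(J)).
\]
It follows from \eqref{e:all} that $\mu(f\,|\,C_k)=\bar f+O(\theta)$.

The events $C_k$ with $k$ even are independent under $\mu$. The average over these $k$ of $\one_{C_k}/\mu(C_k)$ has mean $1$ and variance $O(1/(N\theta))$. Therefore
\[
|\mu(f)-\bar f|\le C\theta+C(N\theta)^{-1/2}\le CN^{-1/3}.
\]

\paragraph{3. From soft meetings to collisions.}
By \eqref{e:all}, it remains to prove that
\begin{equation}\label{e:HI}
|f_k^+(H)-f_k^+(I)|\le C\rho' .
\end{equation}
For $W\in\{H,I\}$, start the soft chain from $\mu(\cdot\,|\,A_k^+(W))$. Let $\sn\ge1$ be the first step in which particle $k$ or $k+1$ has a meeting. By Lemma \ref{l:free}(4), $\sn\le C/\delta$ unless the chain is killed earlier. Let $\nu^W$ be the law of $X_\sn$ on the event of survival. It has mass at most one.

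The chain does not return to $A_k^+(W)$ before time $\sn$. As in Kac's lemma, we deduce that
\begin{equation}\label{e:kac}
\sum_{n\ge0}\mathsf P(X_n\in\cdot\,,\ n<\sn)\le\mu/\mu(A_k^+(W)).
\end{equation}
Indeed, after multiplication by $\mu(A_k^+(W))$, the $n$th term has density at most the probability that the dual chain first visits $A_k^+(W)$ at time $n$. These events are disjoint.

By \eqref{e:kac}, the set $\cB$ is visited before time $\sn$ with probability $O(\rho^2)$. Also, $1-\|\nu^I\|\le CN\epsilon/(\delta\rho')\le C\rho'$. Summing \eqref{e:harm} along the path, we get
\[
|f_k^+(W)-\nu^W(f)|\le CN\rho+1-\|\nu^W\| .
\]
So \eqref{e:HI} will follow once we show that the positive part of $\nu^I-\nu^H$ has mass $O(\rho')$.

Outside $\cB$, there is only one meeting in step $\sn$. Up to $O(\rho^2)$, we may thus write $\nu^W=\nu^W_{k-1}+\nu^W_k+\nu^W_{k+1}$, according to the bond of this meeting. At an end of the chain, one term is absent.

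Let $C_0\ge2$ be a large constant, and let $\zeta_m(u,v)$ be as in Lemma \ref{l:free}. Call the speeds on bond $k$ \emph{stable} if $\big||\zeta_m|-\hat w\big|>C_0\rho'$ for all $m\le C/\delta$. By Lemma \ref{l:free}(3), they are stable with probability $1-O(\rho')$. For stable speeds, the next meeting of the free motion on bond $k$ comes after a number $m_*(u,v)\le C/\delta$ of round trips of particle $k$. This number does not depend on the initial parameter $w\in[-2\rho',2\rho']$.

\paragraph{4. The next meeting is with a third particle.}
We show that $\|\nu^I_{k-1}-\nu^H_{k-1}\|\le C\rho'$. The case of $k+1$ is symmetric.

Cut bond $k$, so that particles $1,\dots,k$ and $k+1,\dots,N$ evolve as two independent soft chains. This changes nothing before the first meeting on bond $k$, unless $\cB$ is visited. Up to $O(\rho')$, the measure $\nu^W_{k-1}$ is therefore the law of the cut chain after its first meeting on one of the bonds $k\pm1$, restricted to the following event:
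\begin{itemize}
\item the initial speeds are stable, and the chain survives;
\item this meeting is on bond $k-1$ only;
\item it comes before particle $k$ has completed $m_*$ round trips.
\end{itemize}
Let $D^W(y)$ be the density of this measure with respect to $\mu$, multiplied by $\mu(A_k^+(W))$. It vanishes unless $y$ has a meeting on bond $k-1$ dated in $(-1,0]$. Such states have measure $O(\delta)$.

We compute $D^W(y)$ by running the dual cut chain from $y$. Its first step undoes the encounter on bond $k-1$ and then the kick $s$. Particle $k$ is left with a wall time $b_0$ and a speed $u(s)=\sqrt{2(e_*+s)}$, where $b_0$ and $e_*$ depend only on the states of particles $k-1$ and $k$ in $y$. Its earlier visits to the right wall occur at the times
\[
a_m=b_0-(2m-1)/u(s),\qquad m\ge1 .
\]
Let $\chi_m$ indicate that $a_m$ forms a pair with $w\in W$ with the free motion of particle $k+1$ issued from $y$. Let $v$ be the speed of that particle. Then
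\[
D^W(y)=\mathsf E^*_y\sum_{m\ \rm admissible}\chi_m .
\]
Here $m$ is admissible if $(u(s),v)$ is stable, if $m\le m_*$, and if both halves survive with no further meeting on the bonds $k\pm1$, back to the integer time that follows the date of the pair.

The conditions on the speeds and on the left half read $m\le M_1$, and those on the right half read $m\le M_2$, in both cases up to an error of one unit in $m$. The number $M_1$ depends on the left half, on its noise and on $v$. It does not depend on the phase of particle $k+1$. The number $M_2$ can be chosen independent of the left noise, because $s$ moves $a_m$ by only $O(\sigma/\delta)\ll1$. Neither number depends on $W$.

We bound the sum from above and below by sums over $m\le M_1\wedge M_2\pm1$. To these we apply Lemma \ref{l:fourier}, where $\mathsf E$ is the average over the left noise and the integral is over the state of particle $k+1$. The supremum in that lemma takes care of $M_2$. We obtain
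\[
\big\|D^W-|W|D\big\|_{L^1(\mu)}\le C\delta^{11/10},\qquad D(y)=\frac{\delta v}2\,\mathsf E_y^*(M_1\wedge M_2).
\]
The function $D$ does not depend on $W$. Dividing by $\mu(A_k^+(W))=c_k\delta|W|\ge c\delta\rho$ proves the claim.

\paragraph{5. The next meeting is between the same particles.}
We show that $\nu^I_k\le\nu_k^H$ up to a measure of mass $O(\rho')$. Consider the samples, made of an initial state and a noise, that contribute to $\nu^I_k$. Discard those for which one of the following holds:
\begin{itemize}
\item $\cB$ is visited before time $\sn$;
\item the speeds $u,v$ are not stable, or one of them is within $\kappa$ of an endpoint of its interval;
\item the initial meeting is dated within $2\kappa$ of an integer;
\item the last kick $s$ on bond $k$ satisfies $|s|>(1-\kappa)\sigma$;
\item before time $\sn$, a pair on one of the bonds $k\pm1$ has $\hat w\le|w|\le\hat w+C_0\rho'$.
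\end{itemize}
The first four cases have probability $O(\rho')$. For the last one, we argue as in Step 2. Each half has a bounded initial density and evolves on its own until time $\sn$. Each of the at most $C/\delta$ steps then contributes $O(\delta\rho')$, by Lemma \ref{l:free}(1).

Take a remaining sample. Let $a_*,b_*$ be the wall times of its second meeting, which is reached after $m$ and $m'$ round trips of the two particles. Since the initial state is not in $\cB$, we have $m,m'\ge c\kappa/\delta$. Keep $a_*$ and $b_*$ fixed, and replace the energies $(e,e')$ by $(e+r,e'-r)$. The parameter of the initial meeting becomes
\[
w(r)=\delta^{-1}\big(a_*-b_*-2m\,\tau(e+r)+2m'\tau(e'-r)\big).
\]
Its derivative is positive, of order $m/\delta$, and $w''/w'=O(1)$. Let $\ell$ be the increasing affine bijection from $I$ to $H$, and choose $r$ such that $w(r)=\ell(w(0))$. Then $|r|\le C\delta^2/\kappa\ll\kappa\sigma$. Finally, replace the last kick $s$ by $s-r$, and leave everything else unchanged.

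The new sample starts in $A_k^+(H)$. The wall times of the two particles between the meetings have moved by at most $C\delta\rho'$, with $C$ independent of $C_0$. If $C_0$ is large enough, no meeting and no singular pair is created in between. The other particles follow the same paths as before. After the kick, the second meeting has exactly the same data as before. So the new sample survives, contributes to $\nu_k^H$, and has the same endpoint $X_\sn$.

This map of samples is injective. Indeed, the new sample determines $a_*,b_*,m,m'$ through its next meeting, and then $r$ through $\ell^{-1}$. In the coordinates $(a_*,b_*,e+e',e,s)$, which differ from the canonical ones by a volume-preserving change, the map is triangular. Its Jacobian is
\[
\frac{|H|}{|I|}\,\frac{w'(0)}{w'(r)}=\frac{\mu(A_k^+(H))}{\mu(A_k^+(I))}\,(1+O(\delta)).
\]
Hence $\nu_k^H$ dominates $1-O(\delta)$ times the remaining part of $\nu_k^I$. This proves \eqref{e:HI}, and the lemma. \qed

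\section{Proof of Lemma \ref{l:shadow}}\label{s:shadow}

Fix the whole sequence of noises. Call $x\in B_\emptyset$ \emph{good} if the noisy orbit of $x$ is alive at time $n$ and if, in the state $x$:
\begin{itemize}
\item all positions lie in $[\kappa,1-\kappa]$;
\item all speeds are at distance at least $\kappa$ from the endpoints of their intervals;
\item no meeting is dated in $[0,\kappa/\delta]$.
\end{itemize}
These three conditions remove a set of measure at most $CN\kappa/\rho\le C\rho$.

We construct an injective map $S$ from the good points into $B_\emptyset$, with Jacobian $1+O(\kappa)$. The Hamiltonian orbit of $Sx$ will have the itinerary of the noisy orbit of $x$, and will satisfy $\mathcal G$. The lemma then follows by changing variables and averaging over the noise.

\paragraph{1. Equations for an orbit.}
Fix a good point $x$. By the definition of $\cB$, its encounters are separated by times at least $\kappa/\delta$. So there are at most $\kappa^{-2}$ of them, and factors of this size are absorbed in $\tO$. We index them by $j$ in chronological order. Let $s_j$ be the kick used at $j$, with $s_j=0$ at collisions.

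Attach a label to each particle, and let the two labels be exchanged at each collision. A \emph{flight} $\ell$ is the part of the history of a label that ends at an encounter and begins at its previous one. The first flight of label $i$ begins instead at its first positive wall time $a_i^0$. A flight has an energy $e_\ell$. Its final wall time exceeds its initial one by $m_\ell\,\tau(e_\ell)$, where the integer $m_\ell$ satisfies
\[
c\kappa\le\delta m_\ell\le\kappa^{-1}.
\]
We now freeze the combinatorial data: the labels at each encounter, the integers $m_\ell$, and the smooth branch of Lemma \ref{l:enc} used at each encounter.

Let $\Delta_j$ be the energy gained at $j$, kick included, by the label that arrives from the left. It vanishes at passive encounters. Our unknown is the vector $\Delta$ of the $\Delta_j$ at active encounters. Our parameters are the initial wall times $a^0_i$ and the \emph{final} energies $e_i^{\rm f}$ of the labels.

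Define a vector $c_\ell$ as follows. If the label of $\ell$ takes part in $j$, at the end of $\ell$ or later, let $c_{\ell j}$ be $+1$ or $-1$ according as it arrives from the left or from the right. Otherwise let $c_{\ell j}=0$. Let $i(\ell)$ be the label of $\ell$, and let $i,i'$ be the left and right labels at $j$, with incoming energies $e_j,e'_j$. By Lemma \ref{l:enc},
\begin{align}
e_\ell&=e^{\rm f}_{i(\ell)}-c_\ell\cdot\Delta,\notag\\
w_j&=\delta^{-1}\Big(a_i^0-a_{i'}^0+\sum_\ell c_{\ell j}\,m_\ell\,\tau(e_\ell)\Big)+\sum_{j'<j}\pm\psi\big(w_{j'},e_{j'}+s_{j'},e'_{j'}-s_{j'}\big).\label{e:w}
\end{align}
The last sum collects the shifts $\psi_1$ or $\psi_2$ received earlier by the labels $i$ and $i'$. These formulas define all $w_j$ recursively as functions of $\Delta$. An orbit corresponds to a solution of
\begin{equation}\label{e:F}
\cF_j:=\Delta_j-s_j-\delta\,g\big(w_j,e_j+s_j,e'_j-s_j\big)=0\qquad(j\text{ active}).
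\end{equation}

\paragraph{2. Solving them without noise.}
Keep $(a^0,e^{\rm f})$ equal to their values on the noisy orbit, and let $\bar\Delta$ be its solution of \eqref{e:F}. Replace each $s_j$ by $ts_j$ with $0\le t\le1$. Write $\Delta=\bar\Delta+\delta^2z$, with $|z|\le\delta^{1/4}$ in the Euclidean norm.

Differentiate \eqref{e:w}, using $\partial_w\psi=\tO(\delta)$. As long as the arguments of $g$ and $\psi$ stay within $\kappa/4$ of their values on the noisy orbit, we get
\begin{equation}\label{e:G}
\partial_zw=\mathsf G+\tO(\delta),\qquad\partial_tw=\tO(\sigma),\qquad
\mathsf G=\sum_\ell\delta m_\ell\,|\tau'(e_\ell)|\;c_\ell\,c_\ell^{\mathsf T}.
\end{equation}
Here $\mathsf G$ is evaluated on the noisy orbit. So these arguments move by only $\tO(\delta^{1/4})$, and \eqref{e:G} holds for all the $(z,t)$ considered.

Restrict $\mathsf G$ to the active encounters. Let $\ell$ be a flight that ends at $j$, and let $\ell'$ be the next flight of the same label, with $c_{\ell'}=0$ if there is none. Then $z_j=\pm(c_\ell\cdot z-c_{\ell'}\cdot z)$. Hence $|z|^2\le4\sum_\ell(c_\ell\cdot z)^2$, and $\mathsf G\ge c\kappa$.

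Let $\mathsf D$ be the diagonal matrix of the values of $\partial_wg$ at the active encounters of the noisy orbit. By Lemma \ref{l:enc}, $\|(\mathsf{DG})^{-1}\|\le C/\kappa$, and
\begin{equation}\label{e:dF}
\delta^{-1}\partial_z\cF=-\mathsf{DG}+\tO(\delta^{1/4}),\qquad\delta^{-1}\partial_t\cF=\tO(\delta^{1/2}).
\end{equation}
Thus $z\mapsto z+(\mathsf{DG})^{-1}\delta^{-1}\cF$ is Lipschitz with constant $1/2$ on our ball, and it moves the center by $\tO(\delta^{1/2})$. For each $t$, equation \eqref{e:F} has a unique solution in the ball, and this solution satisfies $|z|\le\delta^{1/3}$.

Let $Sx$ be the initial state given by the solution for $t=0$. Along this solution, all wall times differ from those of the noisy orbit by $\tO(\delta^{4/3})\ll\kappa\delta$, and all energies differ by $\tO(\delta^2)$. The noisy orbit is $2\kappa$-regular at each step. By induction on the steps, the new path is $\kappa$-regular and has the same meetings, of the same types, in the same steps. So it is the Hamiltonian orbit of $Sx$. It has the same combinatorial data and the same itinerary, and it satisfies $\mathcal G$. Also $Sx\in B_\emptyset$, since $x$ is good.

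\paragraph{3. Injectivity.}
Suppose that $Sx=Sx'$. The two noisy orbits then have the same combinatorial data, the same kicks and the same $(a^0,e^{\rm f})$. Their vectors $\Delta$ solve \eqref{e:F} for $t=1$, and they differ by at most $2\delta^{1/3}$ in the variable $z$. By uniqueness they are equal, so $x=x'$.

\paragraph{4. The Jacobian.}
Let $e^0$ be the vector of the initial energies. For the frozen combinatorial data, let $\Xi_t$ be the map $(a^0,e^0)\mapsto(a^0,e^{\rm f})$ given by the forward dynamics with kicks $ts_j$. We claim that
\begin{equation}\label{e:hill}
\det D\Xi_t=\det\partial_\Delta\cF ,
\end{equation}
where the derivative on the right is taken at fixed $(a^0,e^{\rm f})$.

Indeed, $e^{\rm f}=e^0+\mathsf B\Delta$ for a constant matrix $\mathsf B$. At fixed $(a^0,e^0)$, the difference $\cF_j-\Delta_j$ depends only on the earlier transfers. So $\mathsf U=\partial_\Delta\cF+(\partial_{e^{\rm f}}\cF)\,\mathsf B$ is triangular with unit diagonal. Therefore
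\[
\det D\Xi_t=\det\big(1-\mathsf B\mathsf U^{-1}\partial_{e^{\rm f}}\cF\big)
=\det\big(1-\mathsf U^{-1}(\partial_{e^{\rm f}}\cF)\,\mathsf B\big)=\det\partial_\Delta\cF .
\]

By \eqref{e:dF}, these determinants do not vanish. Nearby good points have the same combinatorial data, so by uniqueness $S$ agrees near $x$ with the local diffeomorphism $\Xi_0^{-1}\circ\Xi_1$. Its Jacobian is the ratio of the determinants \eqref{e:hill} for $t=1$ and $t=0$. By \eqref{e:dF}, both matrices have the form $-\delta^{-1}\mathsf{DG}\,(1+\tO(\delta^{1/4}))$, and their size is at most $\kappa^{-2}$. The ratio is thus $1+\tO(\delta^{1/4})=1+O(\kappa)$. Since Lebesgue measure is $da^0\,de^0$, the proof is complete. \qed

\section{Uncoupled dynamics}\label{s:free}

Under $\mu$, the particles are independent. Given its speed $v$, a particle hits a given wall at the times $\frac2v(\beta+\mathbb Z)$, where the \emph{phase} $\beta$ is uniform on $\R/\mathbb Z$.

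\subsection{Counting meetings}

For a bond with speeds $u,v$, let $\delta\zeta_m$ be the representative of $2m/u$ modulo $2/v$ that is closest to zero. After $m$ round trips of the left particle, a pair with parameter $w$ is followed by a pair with parameter $w+\zeta_m$.

\begin{lemma}\label{l:free}
The following holds under $\mu$, for every bond.
\begin{enumerate}
\item Let $W\subset[-C,C]$ be an interval, which may depend on the speeds. Given the speeds, the mean number of pairs with $w\in W$ that are dated in a given interval of length $t$ is $\delta|W|\,t\,uv/4$. Given everything except the phase of one particle of the bond, it is at most $C\delta|W|(1+t)$.
\item For $M\ge c\kappa/\delta$, the probability that $|\zeta_m|\le C$ for some $1\le m\le M$ is $O(\delta M)$.
\item For $r\le1$, the probability that $\big||\zeta_m|-\hat w\big|\le r$ for some $1\le m\le C/\delta$ is $O(r)$.
\item There is always some $1\le m\le C/\delta$ with $|\zeta_m|\le1$.
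\end{enumerate}
\end{lemma}

\begin{proof}
Each wall time of the left particle belongs to a pair with $w\in W$ with probability $\delta|W|v/2$, and these wall times have frequency $u/2$. This and the symmetric statement give (1).

Next, let $\alpha=v/u$, so that $|\zeta_m|=2\|m\alpha\|/(\delta v)$. The variable $\alpha$ has density $O(1/\rho)$ on an interval of length $O(\rho)$. The condition in (3) implies
\[
\|m\alpha\|=\tfrac\delta2\max(1,\alpha)+O(\delta r).
\]
This set meets each interval of length $1/m$ in measure $O(\delta r/m)$. Its probability is thus at most $C\delta r\,(1+1/(\rho m))$. Summing over $m$ gives (3). The same bound with $r=1$ gives (2), since $\rho^{-1}\log M\le CM$. Claim (4) is Dirichlet's theorem.
\end{proof}

We can now check \eqref{e:bad}. A given condition of width $\kappa$ on a speed, or on $u-v$, has probability $O(\kappa/\rho)$. So by (1), the first and third parts of $\cB$ have measure $O(N\delta\kappa/\rho)$. For the second part, two meetings on different bonds cost $O(\delta\kappa)$ by (1), and two meetings on the same bond cost $O(\delta\kappa)$ by (1) and (2). In total,
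\[
\mu(\cB)\le CN\delta\kappa/\rho+CN^2\delta\kappa\le C\delta\rho^3 .
\]

\subsection{Averaging over one kick}

The last lemma says that one kick is enough to make the number of later meetings almost independent of the phase of the other particle.

\begin{lemma}\label{l:fourier}
Let $\mathsf E$ be the expectation on an auxiliary probability space that carries the following random variables:
\begin{itemize}
\item a time $a$;
\item a speed $u\in[\mathsf v_-/2,1/3]$, with density at most $C/\sigma$ on an interval of length $C\sigma$;
\item for each $v$, an integer $0\le M_1(v)\le C/\delta$.
\end{itemize}
Let $y$ be the state of one particle under $\mu$, and let $v$ be its speed. Fix one of its walls, a sign $\pm$, and an interval $W$ with $|W|\le1$. Let $\chi_m$ indicate that the free motion of $y$ hits this wall at a time in $a\pm2m/u+\delta W$. Then
\[
\int\sup_{M\ge0}\Big|\,\mathsf E\sum_{m=1}^{M\wedge M_1(v)}\Big(\chi_m-\frac{\delta|W|v}2\Big)\Big|\;\mu(dy)\le C\delta^{1/10}.
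\]
\end{lemma}

\begin{proof}
Fix $M$ first, and let $Y_M(\beta,v)$ be the expression inside the modulus. We have $\chi_m=\chi(\beta-va/2\mp mv/u)$, where $\chi$ is the indicator of an arc of length $\delta|W|v/2$. So $Y_M$ has mean zero in $\beta$. Summing the geometric series in $m$, its $l$th Fourier coefficient is bounded by
\[
C\min(\delta,1/|l|)\,Z_l(v),\qquad Z_l(v)=\mathsf E\min\big(C/\delta,\ \|lv/u\|^{-1}\big).
\]
Averaging over $u$ at fixed $v$, and then over $v$ at fixed $u$, gives
\[
\sup_vZ_l\le C\Big(1+\frac1{|l|\sigma}\Big)\log\frac1\delta,\qquad\int Z_l\,d\mu\le\frac C\rho\log\frac1\delta .
\]
By Parseval's identity, and since $\rho\ge\delta^{1/20}$,
\[
\int Y_M^2\,d\mu\le\frac{C\log^2(1/\delta)}\rho\sum_{l\ne0}\min\Big(\delta,\frac1{|l|}\Big)^2\Big(1+\frac1{|l|\sigma}\Big)
\le\frac{C\delta^{1/2}\log^3(1/\delta)}\rho\le C\delta^{2/5}.
\]
Thus $\int|Y_M|\,d\mu\le C\delta^{1/5}$.

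Apply this to $O(\delta^{-1/10})$ equally spaced values of $M$ in $[0,C/\delta]$. Between two consecutive values, $\mathsf E\sum\chi_m$ is monotone in $M$, and the subtracted term varies by $O(\delta^{1/10})$. The bound on the supremum follows.
\end{proof}

\end{document}
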